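\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem*{reftheorem}{Theorem}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introprop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem*{propone}{Proposition 1}
\newtheorem*{cor}{Corollary}
\newtheorem*{branch}{Branching Lemma}
\newtheorem*{marg}{Margulis Lemma}
\newtheorem*{lal}{Linear algebra lemma}
\newtheorem*{cover}{Covering Lemma}
\newtheorem*{cluster}{Cluster Lemma}
\newtheorem*{tube}{Tube Lemma}
\newtheorem*{orbit}{Orbit Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Diam}{Diam}
\title{Volume, entropy, and the topology of negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider closed Riemannian manifolds of dimension $n \ge 4$ with sectional curvature at most $-1$, volume entropy at most $H$, and volume at most $V$. We prove that they fall into finitely many homotopy types. No lower bound on the curvature is assumed. We also prove that their diameters and Betti numbers are at most $C(n,H) V$.
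\end{abstract}

\maketitle

In 1978, Gromov discovered that outside of dimension 3, the volume of a negatively curved manifold controls its topology. His argument, like its later refinements, needs the curvature to be bounded from below. In this paper, we prove results of the same kind using a bound on the growth rate of the universal cover.

Here is Gromov's result \cite{G1}.

\begin{reftheorem} (Gromov) If $n \ge 4$, then there are only finitely many homotopy types of closed $n$-manifolds with sectional curvature $-1 \le K < 0$ and volume at most $V$.
\end{reftheorem}

Gromov also bounded the diameter in terms of $V$, and he proved that the Betti numbers are at most $C V$ (see \cite{BaGS}). More recently, Bader, Gelander, and Sauer \cite{BGS} proved that the torsion in homology has order at most $C^V$, and that there are at most $V^{CV}$ homotopy types when $V$ is large.

The entropy of a closed Riemannian manifold $M$ is the exponential growth rate of balls in its universal cover $X$.
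$$ h(M) := \lim_{t \to \infty} \frac{1}{t} \log \Vol B_X(x,t). $$
A lower curvature bound gives an upper bound on the entropy. The entropy bound is much weaker. For example, it survives any bilipschitz change of the metric, up to a constant factor. Besson, Courtois, Gallot, and Sambusetti have a program to replace lower curvature bounds by entropy bounds throughout the theory of negative curvature \cite{BCGS1, BCGS2}. The following is a special case of their finiteness theorem.

\begin{reftheorem} (Besson, Courtois, Gallot, Sambusetti) There are only finitely many homotopy types of closed manifolds with $K \le -1$, entropy at most $H$, and diameter at most $D$.
\end{reftheorem}

This leaves the question whether a volume bound can take the place of the diameter bound, as it does in Gromov's theorem. In dimension 3 it cannot, because of hyperbolic Dehn filling. We show that it can in all higher dimensions, and we recover the estimates known for bounded curvature.

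\begin{introtheorem} For every $n \ge 4$ and every $H$, there is a constant $C$ with the following properties. The closed $n$-manifolds with $K \le -1$, entropy at most $H$, and volume at most $V$ fall into at most $(V+2)^{CV}$ homotopy types. If $M$ is one of them, then its Betti numbers over any field are at most $CV$. If $M$ is orientable, then the torsion subgroup of $H_*(M, \mathbb{Z})$ has order at most $C^V$.
\end{introtheorem}

(For $n \ge 5$, the same count holds for homeomorphism types, by the rigidity theorem of Farrell and Jones \cite{FJ}.)

The volume controls the geometry too.

\begin{introtheorem} Let $M$ be a closed manifold of dimension $n \ge 4$ with $K \le -1$, entropy at most $H$, and volume $V$. Then the diameter of $M$ is at most $CV$ and its injectivity radius is at least $C^{-V}$, where $C = C(n,H)$.
\end{introtheorem}

The bounds for the diameter, the first Betti number, and the number of homotopy types are sharp up to the value of $C$.

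In the work on bounded curvature, one covers the thick part of $M$ by small balls, and each ball meets a bounded number of others. Some generalizations, such as \cite{CS}, take a packing bound of this kind as a hypothesis. In \cite{BCGS1}, it is deduced from the entropy, but only at scales larger than the diameter. We have no such bound at individual points. The example to keep in mind is a smoothed cone singularity with a huge angle, surrounded by a very wide collar. Our main new estimate says that a packing bound holds on average.

\begin{introprop} Let $M = X/G$ be a closed $n$-manifold with $K \le -1$ and entropy at most $H$, where $H \ge 1$. Let $0 < r \le 1$, and let $P \subset X$ be a $G$-invariant $r$-separated set. Let $k(p)$ be the number of points of $P$ within distance $1$ of $p$. Then
$$ \sum_{p \in P/G} k(p)^{\frac{1}{40H}} \le C(n,H,r) \Vol(M). $$
\end{introprop}

The idea is that many geodesics fan out from a crowded spot. If crowded spots are common, then there is not enough volume to keep their fans apart. The collisions between fans produce a rapidly branching tree in $X$, which makes the entropy too large.

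To prove Theorem 1, we use Proposition 1 to cover the thick part of $M$ by balls whose nerve has linear size. To prove Theorem 2, we need to bound the radius of a Margulis tube. For this we borrow an idea of Guth \cite{Gu}, who used determinant bounds for simplicial boundary matrices to show that a hyperbolic 3-manifold with a short geodesic is topologically complicated. In our setting, the determinant bound lets us sweep out the boundary of a tube by sets of size at most $C^V$. If the tube were very wide, these sets would look too small from the core geodesic to sweep out the sphere of directions.

Section 1 collects the tools we need. Section 2 derives Theorem 1 from Proposition 1, which is proved in Section 3. Section 4 contains the proof of Theorem 2 and an application to maps of non-zero degree. Section 5 supplies a proof of the form of the Margulis lemma that we use, and Section 6 discusses sharpness.

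Notation: Throughout, $M = X/G$ is a closed connected $n$-manifold with $K \le -1$, volume $V$, and entropy at most $H$. We may assume that $H \ge 1$. The letter $C$ stands for various constants depending only on $n$ and $H$, except in Section 3, where they also depend on $r$.

\section{Background}

We begin with Gromov products, defined by
$$(x,y)_w = \tfrac12 \big( d(w,x) + d(w,y) - d(x,y) \big).$$
This quantity is 1-Lipschitz in each of the three points. The space $X$ is CAT($-1$), and so it is $(\log 2)$-hyperbolic \cite{NS}. In particular,
\begin{equation} \label{hyp}
(x,z)_w \ge \min \{ (x,y)_w, (y,z)_w \} - 1.
\end{equation}
An equivalent form of this inequality is
\begin{equation} \label{four}
d(x,y) + d(z,w) \le \max \{ d(x,z) + d(y,w), \ d(x,w) + d(y,z) \} + 2.
\end{equation}

We also need an estimate at small scales. Let $c$ and $c'$ be the unit speed geodesics from $q$ to $y$ and to $y'$. As long as both are defined,
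\begin{equation} \label{conv}
d(c(t), c'(t)) \le e^{t - (y,y')_q}.
\end{equation}
By comparison, it suffices to check this in the hyperbolic plane. Suppose that the geodesics have lengths $l, l'$ and meet at angle $\theta$. By the law of cosines, $\sinh l \, \sinh l' \, \sin^2 (\theta/2) \le \sinh^2 (d(y,y')/2)$. The left side of \eqref{conv} is at most $2 \sinh t \, \sin(\theta/2)$. Now use that $\sinh t / \sinh l \le e^{t-l}$ for $t \le l$.

By G\"unther's comparison theorem, balls in $X$ have at least their Euclidean volume. By the same theorem, the map that pushes each point a distance $R$ radially away from $q$ multiplies volumes by at least $e^R$.

The next lemma is a version of the ping-pong argument. It is our way of using the entropy.

\begin{branch} Let $Y \subset X$ be a finite union of $G$-orbits. Consider a rooted tree in which each vertex has $m$ children. Suppose that each vertex $v$ is given a point $x_v \in Y$ and a number $\tau_v \ge 0$ so that
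\begin{enumerate}
\item $(x_{v'}, x_{v''})_{x_v} \le \tau_v$ whenever $v'$ and $v''$ are distinct neighbors of $v$;
\item $\tau_v + \tau_{v'} + 3 < d(x_v, x_{v'}) \le L$ whenever $v$ and $v'$ are neighbors.
\end{enumerate}
Then $\log m \le HL$.
\end{branch}

\begin{proof} Take an embedded path in the tree, with points $x_0, \dots, x_k$ and numbers $\tau_0, \dots, \tau_k$. We claim that $(x_{i+1}, x_k)_{x_i} > \tau_i + 2$ for all $i<k$. For $i = k-1$, this follows from (2). If it holds for some $i>0$, then (1) and \eqref{hyp} give $(x_{i-1}, x_k)_{x_i} \le \tau_i + 1$. Therefore
$$ (x_i, x_k)_{x_{i-1}} = d(x_{i-1}, x_i) - (x_{i-1}, x_k)_{x_i} > \tau_{i-1} + 2, $$
and the claim follows by downward induction.

Suppose that two vertices of the same depth are given the same point. Let $v$ be their last common ancestor, and let $v', v''$ be the children of $v$ that lead to them. The claim and \eqref{hyp} give $(x_{v'}, x_{v''})_{x_v} > \tau_v + 1$, contradicting (1). So the ball of radius $kL$ around the point of the root contains $m^k$ points of $Y$. Since $Y$ has exponential growth rate at most $H$, the lemma follows. \end{proof}

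Next we describe the thick-thin decomposition. Each non-trivial element of $G$ translates along an axis. The stabilizer of this axis is the unique maximal cyclic subgroup containing the element.

\begin{marg} There is a number $0 < \epsilon \le 1$, depending only on $H$, so that for each $x \in X$ the elements $g \in G$ with $d(x,gx) \le \epsilon$ generate a cyclic group.
\end{marg}

This is proved in Section 5. Write $\epsilon = 5a$. Call a maximal cyclic subgroup $E$ \emph{short} if its generator has translation length at most $a$. For a short subgroup, define
$$ \sigma_E(x) = \min_{1 \ne g \in E} d(x,gx), \qquad T_E(t) = \{ x \in X : \sigma_E(x) < t a \}. $$
Each function $d(x,gx)$ is convex and is minimal exactly on the axis. Hence $\sigma_E$ increases strictly to infinity along any ray that starts on the axis and is not contained in it. Also, $\sigma_E$ is 2-Lipschitz.

By the Margulis Lemma, the sets $T_E(5)$ are disjoint. So the tubes $T_E(5)/E$, one for each conjugacy class of short subgroups, embed disjointly in $M$. For $2 \le t \le 4$, let $M_t$ be the complement in $M$ of the smaller tubes $T_E(t)/E$. Using the rays normal to the axis, we see that each of these tubes is a disk bundle over its core geodesic, and that the complement of the core geodesics deformation retracts to $M_t$. We recover $M$ from $M_t$ by attaching one $(n-1)$-cell and one $n$-cell for each tube. Therefore, if $n \ge 4$, then $M_t$ is connected, $\pi_1(M_t) = G$, and $H_i(M_t) = H_i(M)$ for $i \le n-3$.

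Every essential loop through a point of $M_2$ is longer than $a$. In particular, $M$ contains an embedded ball of radius $a/2$, and so $V \ge 1/C$.

Finally, we need some determinant bounds. Part (1) below is well known (see \cite{BGS}), and part (2) is a variant of the estimates in \cite{Gu}.

\begin{lal} Let $n \ge 2$, and let $\mathcal{N}$ be a simplicial complex with at most $N$ simplices of dimension $\le n$.
\begin{enumerate}
\item For $i < n$, the torsion subgroup of $H_i(\mathcal{N}, \mathbb{Z})$ has order at most $(n+1)^{N/2}$.
\item If a loop is non-zero in $H_1(\mathcal{N}, \mathbb{R})$, then it pairs non-trivially with an integral 1-cocycle whose values have norm at most $3^{N/2}$.
\end{enumerate}
\end{lal}

\begin{proof} Each row of the coboundary matrix on $i$-cochains has $i+2$ non-zero entries, all equal to $\pm 1$. By Hadamard's inequality, every minor has norm at most $(i+2)^{N/2}$. The order of the torsion in $H_i$ divides each non-zero minor of maximal size, which proves (1). By Cramer's rule, the kernel of a matrix is spanned by vectors whose non-zero entries are minors, up to sign. Taking $i=1$ proves (2). \end{proof}

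\section{Estimates for the topology}

In this section, we assume Proposition 1 and deduce Theorem 1.

\begin{theorem} Let $n \ge 4$. The closed $n$-manifolds with $K \le -1$, entropy at most $H$, and volume at most $V$ fall into at most $(V+2)^{CV}$ homotopy types. Their Betti numbers over any field are at most $CV$. For the orientable ones, the torsion in integral homology has order at most $C^V$.
\end{theorem}

The proof uses nerves, in the spirit of \cite{BGLM} and \cite{BGS}. It rests on the following lemma.

\begin{cover} There is a finite cover of $M_2$ by open balls of $M$, centered in $M_2$ and of radius at most $a/50$, whose nerve $\mathcal{N}$ has $N \le CV$ simplices of dimension $\le n$.
\end{cover}

\begin{proof}[Proof of Theorem 1] Let $U$ be the union of the balls. The balls are so small that all their intersections are convex, and so $U$ is homotopy equivalent to $\mathcal{N}$. Each function $\sigma_E$ varies by less than $a/10$ on a lift of a ball. Hence $U$ misses the core geodesics, and $M_2$ is a retract of $U$.

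It follows that $H_i(M_2)$ is a direct summand of $H_i(\mathcal{N})$, with any coefficients. There are at most $N$ tubes, because each $T_E(5)/E$ contains a ball of the cover. So the Betti numbers of $M$ are at most $2N$. For $i \le n-3$, the linear algebra lemma bounds the torsion in $H_i(M, \mathbb{Z})$ by $C^N$. If $M$ is orientable, then $H_{n-1}$ and $H_n$ are free, and by Poincar\'e duality $H_{n-2}$ has the same torsion as $H_1$. This proves the bounds on homology.

Now let $U'$ be the union of the balls that meet $M_4$, and let $\mathcal{N}' \subset \mathcal{N}$ be their nerve. We have inclusions of connected sets
$$M_4 \subset U' \subset M_2 \subset U.$$
Since $M_4 \subset M_2$ is a homotopy equivalence, $\pi_1(U')$ maps onto $\pi_1(M_2) = G$. Since $M_2$ is a retract of $U$, this group injects into $\pi_1(U)$. The maps to the nerves given by partitions of unity commute with the inclusions, up to a linear homotopy. Therefore, $G$ is isomorphic to the image of $\pi_1(\mathcal{N}')$ in $\pi_1(\mathcal{N})$.

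So $G$ is determined by a 2-complex with at most $N$ simplices together with a subset of its vertices. There are at most $(N+1)^{CN}$ possibilities for this data. Since $M$ is aspherical, $G$ determines its homotopy type. \end{proof}

To prove the Covering Lemma, we let the radius vary from point to point, as in Gromov's method of admissible balls \cite{G3}. This replaces $k(p)$ by a power of $k(p)$ that is small enough for Proposition 1.

\begin{proof}[Proof of the Covering Lemma] Let $J = \lceil 40 H n \rceil$. Let $r_j = 20^j r$, where $r$ is chosen so that $r_{J+1} = a/10$. Let $P$ be a maximal $r$-separated subset of $M_2$, using the distance in $M$. Its preimage in $X$ is also $r$-separated, and we define $k(p)$ using this preimage.

For $p \in P$, let $n_j(p)$ be the number of points of $P$ in the open ball $B(p, r_j)$. Since $n_1(p) \ge 1$, we can pick $1 \le j \le J$ with
$$ n_{j+1}(p) \le n_{J+1}(p)^{1/J} n_j(p). $$
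We call $j$ the class of $p$. For each $j$, choose a maximal $2r_j$-separated set among the points of class $j$, and take the balls of radius $3 r_j$ around the chosen points. Together these balls cover $M_2$.

Fix a ball of the cover, with center $p$ and class $i$. For $j \ge i$, we count the balls of class $j$ that meet it. Their centers lie within $6 r_j$ of $p$. Among these centers, let $q$ be one that minimizes $n_j$. The balls of radius $r_j$ around the centers are disjoint, and they all lie in $B(q, 13 r_j)$. So the number of centers is at most
$$ n_{j+1}(q) / n_j(q) \le n_{J+1}(q)^{1/J} \le k(p)^{1/J}. $$

Charge each simplex of the nerve to one of its vertices of smallest class. At most $(1 + J k(p)^{1/J})^n \le C k(p)^{1/(40H)}$ simplices of dimension $\le n$ are charged to $p$. Since $r$ depends only on $n$ and $H$, Proposition 1 bounds the total by $CV$. \end{proof}

\section{Packing on average}

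\begin{propone} Let $0 < r \le 1$, and let $P \subset X$ be a $G$-invariant $r$-separated set. Let $k(p)$ be the number of points of $P$ in the closed ball $\bar B(p,1)$. Then
$$ \sum_{p \in P/G} k(p)^{\frac{1}{40H}} \le C V. $$
\end{propone}

We will group the crowded points of $P$ into clusters that are far from each other. This may be impossible to do in a $G$-invariant way, because a cluster can be close to its own translates. So we do it randomly, in a way whose distribution is $G$-invariant.

Fix a measurable fundamental domain $F \subset X$. The \emph{weight} of a random subset of $P$ is the expected number of its points in $F$. We compare weights using the mass transport principle (see \cite{BLPS}). It says that if we move mass around $X$ by a random rule with $G$-invariant distribution, then the expected mass sent from $F$ equals the expected mass received by $F$. To prove it, note that the expected mass going from $F$ to $gF$ equals the expected mass going from $g^{-1}F$ to $F$, and sum over $g$.

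Let $\omega$ be the volume of a Euclidean $n$-ball of radius $r/10$. The set $P/G$ has at most $V/\omega$ points. Define
$$ D = 4 \log(3/r) + 40, \qquad Q = e^{100 H D}. $$

\begin{cluster} There is a constant $m_0(r)$ so that the following holds whenever $\rho \ge 1$ and $m \ge \max\{m_0, e^{100 H \rho}\}$. Consider a random family of pairs $(q, A)$, called clusters, with $G$-invariant distribution. Suppose that in each cluster, $q \in P$ and $A$ is a subset of $P \cap \bar B(q, \rho)$ with at least $m$ points. Suppose that the sets $A$ of different clusters are at distance at least $D$. Then the union of the sets $A$ has weight at most $C m^{-1/(20H)} V$.
\end{cluster}

We first explain how the lemma implies the proposition. The clusters come from the ball-growing procedure used in graph partitioning \cite{A}.

\begin{proof}[Proof of Proposition 1] Fix $\lambda \ge \max \{ m_0, Q \}$. Give the points of $P$ independent uniform labels in $[0,1]$. Each point $q \in P$ takes a turn, in increasing order of the labels, and some points may be removed during the turn. A point takes its turn even if it has already been removed.

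At the turn of $q$, let $A_j$ be the set of points still present in $\bar B(q, 1 + jD)$. If $|A_0| < \lambda$, we do nothing. Otherwise, let $j \ge 0$ be the least index with $|A_{j+1}| \le Q |A_j|$. We declare $(q, A_j)$ to be a cluster of level $j$, and we remove all of $A_{j+1}$.

Let us check that this makes sense. A cluster of level $j$ has at least $\lambda Q^j$ points. On the other hand, a ball of radius $t$ contains at most $C_M e^{2Ht}$ points of $P$, where $C_M$ may depend on $M$ and $P$. So the index $j$ exists and is bounded. Hence each turn can interact with only a bounded number $\Delta$ of other turns. There are at most $\Delta^l$ chains of $l$ successive interactions starting from $q$, and the labels decrease along such a chain with probability at most $1/l!$. So almost surely each turn depends on finitely many earlier turns. The outcome is therefore well defined, and its distribution is $G$-invariant.

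Different clusters are at distance at least $D$ by construction. We apply the Cluster Lemma to the clusters of level $j$, with $\rho = 1 + jD$ and $m = \lambda Q^j \ge e^{100 H \rho}$. Summing over $j$, we see that the union of all the clusters has weight at most $C \lambda^{-1/(20H)} V$. Let each removed point spread a unit mass evenly over the cluster formed at its removal. No point receives more than $Q$. So the set of removed points has weight $w \le C \lambda^{-1/(20H)} V$.

Call a point a survivor if it is never removed. Every point of $P$ has fewer than $\lambda$ survivors within distance 1. Let each survivor send mass $1/\lambda$ to each removed point within distance 1. A survivor with $k(p) \ge 2 \lambda$ sends at least 1, and a removed point receives at most 1. So these survivors have weight at most $w$. Therefore,
$$ \# \{ p \in P/G : k(p) \ge 2 \lambda \} \le 2w \le C \lambda^{-1/(20H)} V. $$
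We sum over dyadic values of $\lambda$, and we use $|P/G| \le V/\omega$ to handle the small values of $k(p)$. This gives the proposition. \end{proof}

\begin{proof}[Proof of the Cluster Lemma] Let $R = (\log m)/(10H)$, and notice that $R \ge 10 \rho$.

Step 1. (Arms and their shadows.) Consider a cluster $(q,A)$. Cut $\bar B(q,\rho)$ into concentric shells of width $r/10$. The number of shells is at most $11 \rho/r$, which is at most $s := (\log m)/r$. Choose the shell that contains the most points of $A - \{q\}$, taking the innermost one in case of a tie. Let $t_q$ be its inner radius, and call these points the \emph{arms} of the cluster. There are at least $|A|/(2s)$ arms. We choose $m_0$ so that this number is at least $2 m^{1/4} + 4$.

For each arm $p$, push the ball $B(p, r/10)$ a distance $R$ radially away from $q$. Call the resulting set $U_p$ the \emph{shadow} of $p$. It has volume at least $\omega e^R$. The shadows within one cluster are disjoint. We say that two arms of different clusters are \emph{linked} if their shadows meet.

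Step 2. (The geometry of a link.) Suppose that $p$ and $p'$ are linked arms, in clusters with centers $q$ and $q'$. In this case we say that $q$ \emph{sees $q'$ through $p$}. Pick $y \in U_p \cap U_{p'}$. There are points $x \in B(p,r/10)$ on $[q,y]$ and $x' \in B(p',r/10)$ on $[q',y]$, both at distance $R$ from $y$. We have $(x,q)_y = (x',q')_y = R$. Since $d(x,x') \ge D-1$, we also have $(x,x')_y \le R - (D-1)/2$. Using \eqref{hyp} twice, we get $(q,q')_y \le R - D/2 + 3$. Therefore,
\begin{equation} \label{see}
(y,q')_q = d(q,y) - (q,q')_y \ge t_q + D/2 - 4.
\end{equation}
Adding the same inequality with $q$ and $q'$ exchanged gives the first half of
\begin{equation} \label{edge}
t_q + t_{q'} + D - 8 \le d(q,q') \le 2(\rho + 1 + R).
\end{equation}
The second half is the triangle inequality.

Now suppose that $q$ sees $q_1$ and $q_2$ through different arms $p_1$ and $p_2$, with corresponding points $y_1$ and $y_2$. At time $t_q$, the geodesic from $q$ to $y_i$ is within $3r/10$ of $p_i$. So at this time the two geodesics are at least $r/3$ apart. By \eqref{conv}, we have $(y_1,y_2)_q \le t_q + \log(3/r)$. Combining this with \eqref{see}, and using \eqref{hyp} twice, we get
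\begin{equation} \label{angle}
(q_1,q_2)_q \le t_q + \log(3/r) + 2 \le t_q + D/4.
\end{equation}

Step 3. (Too many links would raise the entropy.) We claim that there is no non-empty collection of clusters in which every cluster has more than half of its arms linked to arms in the collection.

Suppose there is one. We grow a tree, starting from any cluster in the collection. At each vertex, we choose $\lceil m^{1/4} \rceil$ linked arms, avoiding the arm through which we arrived. We follow one link from each of them to get the children. To each vertex we assign the center $q$ of its cluster and the number $\tau = t_q + D/4$. The neighbors of a vertex are seen through different arms. So by \eqref{edge} and \eqref{angle}, the Branching Lemma applies. It gives
$$ \tfrac14 \log m \le 2H(\rho + 1 + R) \le 2.4 \, HR = 0.24 \log m, $$
which is a contradiction.

Step 4. (Finding disjoint shadows.) We discard clusters in rounds. In a given round, an arm is \emph{free} if it is not linked to an arm of any cluster that remains at the start of the round. We discard every cluster in which at least half of the arms are free, and we \emph{reserve} the shadows of its free arms. The reserved shadows from all the rounds are pairwise disjoint.

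Each cluster has only finitely many links. So if some clusters were never discarded, they would form a collection of the kind excluded in Step 3. Hence every cluster is discarded at some point, and at least half of its shadows are reserved.

Finally, let each point of $A$ spread mass with density $1/|A|$ over the reserved shadows of its cluster. Each point sends at least $\omega e^R/(4s)$. The mass received has density at most 1 everywhere, and so $F$ receives at most $V$. By mass transport, the union of the sets $A$ has weight at most
$$ 4 s \omega^{-1} e^{-R} V \le C (\log m) m^{-1/(10H)} V \le C m^{-1/(20H)} V. \qedhere $$
\end{proof}

\section{The proof of Theorem 2}

\begin{theorem} Let $M$ be a closed manifold of dimension $n \ge 4$ with $K \le -1$, entropy at most $H$, and volume $V$. Then $\Diam(M) \le CV$, and the injectivity radius of $M$ is at least $C^{-V}$.
\end{theorem}

We keep the cover from Section 2, and the number $N \le CV$. The main point is to control the tubes.

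\begin{tube} Let $E$ be a short subgroup, and let $S \subset X$ be the boundary of $T_E(3)$. Then every point of $S$ lies within $CN$ of the axis of $E$.
\end{tube}

\begin{proof} Let $\gamma$ generate $E$, and let $Z$ be the collar $\{ 2a \le \sigma_E \le 4a \}$. It is homeomorphic to $S^{n-2} \times \mathbb{R} \times [0,1]$. Since $n \ge 4$, it is simply connected. We regard $Z/E$ as a subset of $M_2$.

Step 1. (A function with small level sets.) Let $U_E$ be the union of the balls of the cover that meet $Z/E$, and let $\mathcal{N}_E$ be their nerve. Take a partition of unity in which each function is positive exactly on its ball. It gives a homotopy equivalence $\psi: U_E \rightarrow \mathcal{N}_E$, which takes each ball into the open star of the corresponding vertex.

The set $U_E$ lies in $T_E(5)/E$. So a loop in $Z/E$ that represents $\gamma$ is non-zero in $H_1(U_E, \mathbb{R})$. By the linear algebra lemma, there is an integral cocycle $w$ on $\mathcal{N}_E$, with values of norm at most $W = 3^{N/2}$, whose pairing with this loop is an integer $b \ne 0$. Define $f : \mathcal{N}_E \rightarrow \mathbb{R}/\mathbb{Z}$ on the open star of a vertex $v$ by
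$$ f \Big( \sum_{v'} t_{v'} v' \Big) = \sum_{v'} t_{v'} w(v,v') \pmod 1. $$
The formulas for different stars agree because $w$ is an integral cocycle.

Since $Z$ is simply connected, $f \circ \psi$ lifts to a continuous function $u : Z \rightarrow \mathbb{R}$, with $u(\gamma z) = u(z) + b$. Consider the lifts of balls of the cover that meet $S$. They lie in $Z$, and they form at most $N$ orbits under $E$. On each of them, $u$ varies by at most $2W$. Since $|b| \ge 1$, a level set of $u$ meets at most $2W+1$ balls in each orbit. Hence each level set of $u$ in $S$ is covered by $N(2W+1)$ of these balls.

Step 2. (The view from the axis.) Let $x$ be a point on the axis, and let $\rho = d(x,S)$. We show that $\rho \le CN$. We may assume that $\rho \ge 3$. Apart from the two rays along the axis, each ray from $x$ crosses $S$ exactly once, and the crossing point depends continuously on the ray. So $u$ defines a continuous function on the unit sphere of $T_x X$ minus two points. Let $t$ be a median of this function. By comparison with hyperbolic space, each ball from Step 1 is seen from $x$ inside a spherical cap of radius $\theta = C e^{-\rho}$. So the level set $\{ u = t \}$ in the sphere is covered by $N(2W+1)$ such caps.

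Choose two independent uniform points in the sphere. With probability at least $1/4$, we have $u \le t$ at the first point and $u \ge t$ at the second. Almost surely, the great circle through them misses the two axial directions. When both events happen, the circle meets the level set. On the other hand, a uniformly random great circle in $S^{n-1}$ meets a given cap with probability at most $C \theta^{n-2}$. Therefore,
$$ 1/4 \le C N (2W+1) e^{-(n-2) \rho}, $$
and so $\rho \le CN$.

The set $S/E$ is connected, and it is covered by at most $N$ balls of diameter less than 1. So the distance to the axis varies by at most $N$ on $S$, and the lemma follows. \end{proof}

To bound the injectivity radius, we use one more lemma. It is proved in Section 5, where it is also the main step toward the Margulis Lemma.

\begin{orbit} Let $y \in X$ and $R \ge 100$. Suppose that some $c \in G$ satisfies $d(y,cy) = 100R$ and $(c^{-1}y, cy)_y \le R/100$. If $m$ points of $Gy \cap \bar B(y,2R)$ have mutual distances greater than $R$, then $m \le 45 e^{208 HR}$.
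\end{orbit}

\begin{proof}[Proof of Theorem 2] The set $M_2$ is connected and is covered by at most $N$ balls of diameter less than 1. Every point of $T_E(3)$ lies on a normal segment from the axis to $S$. By the Tube Lemma, every point of $M$ lies within $CN$ of $M_2$. Hence $\Diam(M) \le CN \le CV$.

If there are no short subgroups, then the injectivity radius is at least $a/2$. Otherwise, let $\gamma$ generate a short subgroup, and let $\ell$ be its translation length. Take a normal ray from a point $x$ of the axis. It crosses $S$ at a point $z$, at time $\rho \le CN$. Let $y$ be the point of the ray at time
$$ t = 200 \big( \Diam(M) + \rho + \log(1/a) + 1 \big) \le CN. $$

Let $g = \gamma^j$ with $0 < j \le a/\ell$. Then $d(x,gx) \le a$ and $d(z,gz) \ge 3a$. By convexity of the distance, the point of $[x,gy]$ at time $\rho$ is within $2a$ of $gz$. So it is at distance at least $a$ from $z$, and \eqref{conv} gives $(y,gy)_x \le \rho + \log(1/a)$. It follows that
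$$ 1.9 \, t \le d(y,gy) \le 2t + 1. $$

Some conjugate of $\gamma$ has an axis passing within $\Diam(M)$ of $y$. If $c$ is a power of this conjugate, then
$$(c^{-1}y,cy)_y = d(y,cy) - \tfrac12 d(y,c^2y) \le 2 \Diam(M) \le t/100.$$
The values of $d(y,cy)$ for consecutive powers differ by at most $t$. So we can choose $c$ with $d(y,cy) = 100R$, where $t+1 \le R \le 1.5 \, t$. We apply the Orbit Lemma to the points $\gamma^j y$ with $0 \le j \le a/\ell$. It gives $a/\ell \le 45 e^{208HR} \le C^N$. Since $N \le CV$ and $V \ge 1/C$, the injectivity radius is at least $C^{-V}$. \end{proof}

Soma \cite{S} proved that a closed oriented 3-manifold has maps of non-zero degree to only finitely many hyperbolic 3-manifolds, and Guth \cite{Gu} gave an exponential lower bound for their injectivity radii. Our theorems give a counterpart for variable curvature in higher dimensions.

\begin{cor} Let $Y$ be a closed oriented manifold of dimension $n \ge 4$, triangulated with $k$ simplices. Consider the closed oriented $n$-manifolds $M$ with $K \le -1$ and entropy at most $H$ that receive a map of non-zero degree from $Y$. They fall into at most $k^{Ck}$ homotopy types. Each has diameter at most $Ck$ and injectivity radius at least $C^{-k}$.
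\end{cor}

\begin{proof} Thurston's simplex straightening needs only the bound $K \le -1$, and it gives $\Vol(M) \le C k$ (see \cite{G2}). Now apply Theorems 1 and 2. \end{proof}

\section{Appendix 1: The Margulis lemma}

Besson, Courtois, Gallot, and Sambusetti \cite{BCGS1} proved a Margulis lemma whose constant depends on both the entropy and the diameter. They use the entropy to get a doubling estimate for an orbit, and then they apply the structure theorem for approximate groups. We follow the same plan. To keep the diameter out of the estimate, we choose the base point using a theorem of Breuillard and Fujiwara. We begin with the doubling estimate.

\begin{proof}[Proof of the Orbit Lemma] Write the points as $y_i = g_i y$, and set $p_i^{\pm} = g_i c^{\pm 1} y$. Then $(p_i^-,p_i^+)_{y_i} \le R/100$, and so $(p_i^-,p_i^+)_y \le 3R$.

Step 1. (Few indices share both directions.) Fix $i$. We claim that at most 5 indices $j$ satisfy both $(p_i^+,p_j^+)_y \ge 9R$ and $(p_i^-,p_j^-)_y \ge 9R$. For such an index, the same two products based at $y_j$ are at least $7R$. Using \eqref{hyp} twice, we get $(p_i^-,p_i^+)_{y_j} \le R/100 + 2 \le 0.03 R$. If we set $t_j = d(p_i^-, y_j)$, this says that
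$$d(y_j,p_i^+) \le d(p_i^-,p_i^+) - t_j + 0.06 R.$$
For two such indices, we apply \eqref{four} to $y_j, y_{j'}, p_i^-, p_i^+$ and get
$$R < d(y_j,y_{j'}) \le |t_j - t_{j'}| + 0.08R.$$
The numbers $t_j$ lie in an interval of length $4R$, and the claim follows.

Step 2. (Choosing different directions.) For each sign, let $I^\pm$ be a maximal set of indices with $(p_i^\pm,p_j^\pm)_y \le 10R$ for all distinct $i,j \in I^\pm$. To every index $j$ we can assign indices $i^\pm \in I^\pm$ with $(p_j^\pm, p_{i^\pm}^\pm)_y > 10R$. By \eqref{hyp} and Step 1, each pair $(i^+,i^-)$ is assigned to at most 5 indices. Hence $m \le 5 |I^+| |I^-|$. Replacing $c$ by $c^{-1}$ if necessary, we have $|I^+| \ge (m/5)^{1/2}$.

By \eqref{hyp}, for each $j \in I^+$ there is at most one $i \in I^+$ with $(p_j^-,p_i^+)_y > 11R$, and this $i$ is different from $j$. Join $j$ to $i$ by an edge. Each component of the resulting graph has at most one cycle, so the graph is 3-colorable. Let $I$ be the largest color class.

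Step 3. (Ping-pong.) For $i \in I$, let $b_i = g_i c g_i^{-1}$. The point $b_i^{\pm 1} y$ is within $2R$ of $p_i^\pm$. So $96R \le d(y,b_i y) \le 104R$. Moreover, $(b_j^{-1}y, b_i y)_y \le 15R$ for all $i,j \in I$, and $(b_i y, b_j y)_y \le 15R$ when $i \ne j$. We apply the Branching Lemma to the tree of positive words $w$ in the $b_i$, with $x_w = wy$ and $\tau_w = 15R$. It gives $|I| \le e^{104HR}$. Hence $m \le 45 |I|^2 \le 45 e^{208HR}$. \end{proof}

For a finite set $U$ of isometries of $X$, let $L(U) = \inf_y \max_{g \in U} d(y,gy)$. We use the following two results. They are special cases of Theorem 1.4 in \cite{BF} and Corollary 1.7 in \cite{BGT}.

\begin{reftheorem} (Breuillard, Fujiwara) There is an absolute constant $\Lambda \ge 1$ so that if $L(U) \ge \Lambda$, then $U \cup U^2$ contains an element of translation length at least 1.
\end{reftheorem}

\begin{reftheorem} (Breuillard, Green, Tao) If $A$ is a finite non-empty subset of a group and $|A^2| \le \kappa |A|$, then $A$ is covered by $\nu(\kappa)$ left cosets of a subgroup which is nilpotent modulo a finite normal subgroup.
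\end{reftheorem}

\begin{proof}[Proof of the Margulis Lemma] Let $\epsilon < 1$, and let $S = \{ g \in G : d(x,gx) \le \epsilon \}$. We may assume that $S \ne \{1\}$, so that $L(S^k)$ tends to infinity. Let $k$ be the least power of 2 with $L(S^k) \ge \Lambda$. Since $L(S^k) \le k \epsilon$, we have $k \ge 1/\epsilon$. Also $L(S^k) \le 2L(S^{k/2}) < 2 \Lambda$. Choose a point $y$ that is moved at most $2 \Lambda$ by every element of $S^k$, and write $|g| = d(y,gy)$.

By the theorem of Breuillard and Fujiwara, there is an element $b$ with translation length at least 1 and $|b| \le 4 \Lambda$. The sequence $f(j) = 2^{-j} |b^{2^j}|$ is non-increasing and lies in $[1, 4\Lambda]$. So we can find $j$, bounded by an absolute constant, with $2^j \ge 10^4 \Lambda$ and $f(j) - f(j+1) \le 10^{-4}$. Let $c = b^{2^j}$ and $R = |c|/100$. Then $R$ is bounded by an absolute constant, $R \ge 100 \Lambda$, and
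$$ (c^{-1}y,cy)_y = 2^j \big( f(j) - f(j+1) \big) \le R/100. $$

Let $A = \{ g \in G : |g| \le R \}$. This set contains $S^k$. Choose a maximal family of points $g_i y \in \bar B(y,2R)$ with mutual distances greater than $R$. The sets $g_i A$ cover $A^2$. By the Orbit Lemma, $|A^2| \le \kappa |A|$, where $\kappa$ depends only on $H$. The group $G$ is torsion-free, and its nilpotent subgroups are cyclic. So the theorem of Breuillard, Green, and Tao covers $S^k$ by $\nu = \nu(\kappa)$ left cosets of a cyclic group $E$.

Now take $\epsilon < 1/\nu$, so that $k > \nu$. The sets $E \subset SE \subset \dots \subset S^k E$ each consist of at most $\nu$ cosets, and so two consecutive ones are equal. Hence $\langle S \rangle \cap E$ has finite index in $\langle S \rangle$. A torsion-free virtually cyclic group is cyclic, and we are done. \end{proof}

The function $\nu$ is the only source of ineffective constants in this paper.

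\section{Appendix 2: Sharpness}

First we check that the hypotheses are needed. In dimension 3, the hyperbolic Dehn fillings of a knot complement have entropy 2 and bounded volume. They include infinitely many homotopy types, and their diameters are unbounded. Without the entropy bound, we could shrink any closed hyperbolic manifold until its volume is less than 1, keeping $K \le -1$. Finally, $K \le -1$ cannot be weakened to $K \le 0$. The product of a hyperbolic surface of any genus with a small flat torus has entropy 1 and volume as small as we like.

Next we consider the growth rates, for $n \ge 4$ and $H \ge n-1$. Lubotzky \cite{L} showed that there is a closed hyperbolic $n$-manifold whose fundamental group maps onto a non-abelian free group. The finite covers pulled back from the free group have first Betti number at least $cV$. The cyclic covers pulled back from a quotient $\mathbb{Z}$ have diameter at least $cV$. By \cite{BGLM}, there are at least $V^{cV}$ homotopy types of finite covers with volume at most $V$, when $V$ is large. We do not know whether the exponential bound for the injectivity radius in Theorem 2 is sharp.

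\end{document}
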